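\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\A}{{\mathfrak A}}
\newcommand{\V}{{\mathfrak V}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\one}{{\mathbf 1}}
\theoremstyle{plain}
\newtheorem{Lemma}{\sc Lemma}
\newtheorem{Theorem}{\sc Theorem}
\newtheorem{Proposition}{\sc Proposition}
\newtheorem{Corollary}{\sc Corollary}
\newtheorem{Problem}{\sc Problem}
\theoremstyle{remark}
\newtheorem{Remark}{\sc Remark}
\newtheorem{Example}{\sc Example}

\begin{document}

\title[On Higman embeddings]{On Higman embeddings that preserve a group up to a solvable quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every recursively presented group $G$ embeds in a $2$-generated finitely presented group $\Pi$ such that each finitely generated subgroup of the $33$rd derived subgroup of $\Pi$ embeds in a finite direct power of $G$. In particular, a recursively presented group from an arbitrary variety $\V$ is a subgroup of a group from $\V\A^{33}$ that is finitely presented in the class of all groups. It follows that Higman's embedding theorem holds within many classes, among them the groups satisfying a law, the groups without non-abelian free subgroups, and the elementary amenable groups.
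\end{abstract}


\maketitle

{\small \parskip0mm \tableofcontents }

\section{Introduction}

\noindent
Two classical theorems lie behind this paper. B.H.~Neumann and Hanna Neumann \cite{NN} embedded an arbitrary countable group $G$ in a $2$-generated group assembled from copies of $G$, with a metabelian group on top. A group from a variety $\V$ thus lands in $\V\A^2$, where $\A$ is the variety of abelian groups. G.~Higman \cite{Higman} embedded $G$ in a finitely presented group, provided that $G$ is {\it recursively presented}, that is, given by finitely or countably many generators and a recursively enumerable set of relations. His group is built from free constructions and contains non-abelian free subgroups, whatever $G$ is.

We show that Higman's embedding can be made as economical as that of the Neumanns, up to the value of a constant.

\begin{Theorem}\label{main}
Every recursively presented group $G$ embeds in a $2$-generated finitely presented group $\Pi$ such that each finitely generated subgroup of the $33$rd derived subgroup $\Pi^{(33)}$ embeds in a finite direct power of $G$.
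\end{Theorem}

Finite presentations are always meant in the class of all groups. Finitely generated subgroups of finitely presented groups are recursively presented, and a product of proper varieties is proper. So we obtain

\begin{Corollary}\label{law}
For a finitely generated group $G$ the following are equivalent.

(1) $G$ is a subgroup of a finitely presented group with a non-trivial law;

(2) $G$ is a subgroup of a $2$-generated finitely presented group with a non-trivial law;

(3) $G$ is recursively presented and satisfies a non-trivial law.
\end{Corollary}

\begin{Corollary}\label{classes}
Let a class of groups $\mathcal X$ be closed under subgroups, finite direct products and directed unions, and let $H'\in\mathcal X$ imply $H\in\mathcal X$. Then every recursively presented group from $\mathcal X$ embeds in a $2$-generated finitely presented group from $\mathcal X$.
\end{Corollary}

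Corollary \ref{classes} applies, for instance, to groups without non-abelian free subgroups, to elementary amenable and amenable groups, and to sofic groups (see \cite{ES} for their closure properties).

V.H.~Mikaelian and A.Yu.~Olshanskii \cite{MO} studied how close a finitely generated overgroup can stay to a given solvable group. They proved that the abelian subgroups of finitely generated, or of finitely presented, metabelian groups form an explicit class, the Hall groups. In answer to one of their questions, V.A.~Roman'kov \cite{Rom} embedded each finitely generated group from $\V$ in a $4$-generated group from $\V\A$. For finitely presented overgroups, the published results known to us concern special groups. Finitely generated metabelian groups embed in finitely presented metabelian groups by G.~Baumslag \cite{Baum} and V.N.~Remeslennikov \cite{Rem}, and M.W.~Thomson \cite{Thomson} proved the analogue for solvable linear groups. A.Yu.~Olshanskii and M.V.~Sapir \cite{OS} embedded free Burnside groups of large odd exponent $n$ in finitely presented groups with the law $[x,y]^n=1$; see also S.V.~Ivanov \cite{Ivanov}. Higman embeddings in varieties are surveyed in \cite{KS}. The recent embedding theorems \cite{BM,OAI} go in a different direction: they strengthen the finiteness properties of the overgroup. From Theorem \ref{main} we get a statement on all varieties at once.

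\begin{Theorem}\label{var}
Every recursively presented group from a variety $\V$ embeds in a $2$-generated finitely presented group from $\V\A^{33}$. If $\V$ is defined by a recursively enumerable set of laws, then a single such group contains all recursively presented groups from $\V$.
\end{Theorem}

For $\V=\A^l$ the derived length grows by a constant independent of $l$. For $\V=\A$ we get a finitely presented solvable group that contains the countable direct power of $\Q\oplus\Q/\Z$, and hence all countable abelian groups.

Our main tool is the Boolean power $C(X,H)$, the group of locally constant functions from a compact totally disconnected space $X$ to a group $H$. In Sections \ref{tight} and \ref{Boolean} we show that certain extensions of Boolean powers by solvable groups are finitely presented up to a central kernel. This is used twice. In Section \ref{encoding} the relations of $G$ are encoded in the relations of $\Z\wr\Z$. In Section \ref{arbitrary} the latter are reduced to finitely many. The central kernels that arise on the way are dealt with in Section \ref{prelim}. Section \ref{further} contains a lower bound for the constant and two questions.

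\begin{Remark}
We rely on three results from the literature, each stated where it is needed: a criterion for finite presentability of subdirect products \cite{BHMS}, the finite presentability of Abels' groups in positive characteristic \cite{Bux,SR}, and Hochman's simulation theorem \cite{Hochman}. Higman's theorem itself is not used. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. The $m$-th term of the upper central series of $H$ is $Z_m(H)$.
\end{Remark}

\section{Preliminary embeddings and central extensions}
\label{prelim}

Write $H\preceq_k G$ if each finitely generated subgroup of $H^{(k)}$ embeds in a finite direct power of $G$. A finite subset of $H^{(k+l)}$ lies in the $l$-th derived subgroup of a finitely generated subgroup of $H^{(k)}$. Hence $H\preceq_k G_1\preceq_l G$ implies $H\preceq_{k+l}G$.

By a theorem of Bridson, Howie, Miller and Short \cite{BHMS}, {\it a subgroup of a direct product of $n\ge2$ finitely presented groups is finitely presented if it projects onto the product of every two factors.} The constructions in the first lemma go back to \cite{NN}.

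\begin{Lemma}\label{wreath}
(a) A recursively presented group $G$ embeds in the derived subgroup of a recursively presented group $G^\dagger\preceq_1G$, which is finitely generated if $G$ is.

(b) A recursively presented group $G$ embeds in a finitely generated recursively presented group $H\preceq_2G$.

(c) If $\Pi$ is finitely presented, then $\Pi'$ embeds in a $2$-generated finitely presented group $H\preceq_1\Pi$.
\end{Lemma}

\begin{proof}
(a) For $g\in G$ let $\bar g:\Z\to G$ be equal to $g$ on the positive integers and to $1$ elsewhere. Let $G^\dagger$ be the subgroup of the Cartesian wreath product $G\,{\rm Wr}\,\Z$ generated by all $\bar g$ and the shift $s$. The commutators $[\bar g,s]$ form a copy of $G$ supported at one point. A word with exponent sum zero in $s$ represents a function with finitely many jumps, whose values can be computed as words in the generators of $G$. So $G^\dagger\preceq_1G$, and the trivial words can be enumerated.

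(b) List the generators of $G^\dagger$ as $h_1,h_2,\dots$, repeating $s$ infinitely often. Define $f:\Z\to G^\dagger$ by $f(2^i)=h_i$, and $f=1$ elsewhere. Let $H\le G^\dagger\,{\rm Wr}\,\Z$ be generated by $f$ and $\Z$, and let $H_0$ be generated by the shifts of $f$. The supports of two distinct shifts share at most one point, and $H_0$ projects onto every coordinate. Therefore $H_0'$ is the restricted direct power of $(G^\dagger)'$. It contains $H''$ and a copy of $G$, so $H\preceq_2G$. The supports of finitely many given shifts overlap only in a computable finite set. A word in these shifts is trivial if and only if each shift has exponent sum zero and the values on this finite set are trivial. Thus $H$ is recursively presented.

(c) Let $\Pi=\langle g_1,\dots,g_r\rangle$ and $n=2^{2r+1}$. Define $f:\Z_n\to\Pi$ by $f(2^{2i-1})=f(2^{2i})=g_i$, and $f=1$ elsewhere. Define $H_0\le H\le\Pi\wr\Z_n$ as in (b). As before, $H_0$ contains a copy of $\Pi'$. Given distinct $j,k\in\Z_n$, there are two shifts with value $g_i$ at $j$, and at least one of them is trivial at $k$. So $H_0$ projects onto every pair of factors. Hence $H_0$ and its finite extension $H$ are finitely presented.
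\end{proof}

We call a normal subgroup $B$ of a group $H$ a {\it dyadic power of $P$ in $H$} if every finite subset of $B$ lies in a subgroup $P_1\times\dots\times P_n\le B$, $n\ge1$, where each $P_i$ is isomorphic to $P$ and can be halved. By this we mean that there are $g,h\in H$ with
\begin{equation}\label{half}
[P_i^g,P_i^h]=1\quad\text{and}\quad p=p^gp^h\ \text{ for all } p\in P_i .
\end{equation}
In this case $B'$ is a dyadic power of $P'$ in $H$.

\begin{Lemma}\label{dyadic}
For every finitely generated recursively presented group $P$ there is a finitely generated recursively presented group that contains a dyadic power of $P$ with metabelian quotient.
\end{Lemma}

\begin{proof}
Let $B$ consist of the functions $\mathbb R\to P$ with bounded support that, for some $k$, are constant on all intervals $[i2^{-k},(i+1)2^{-k})$. Extend $B$ by the group of maps $x\mapsto2^kx+r$, where $k\in\Z$ and $r\in\Z[1/2]$. This $2$-generated metabelian group is transitive on the dyadic intervals, which gives both (\ref{half}) and finite generation. The trivial words are enumerated as in Lemma \ref{wreath}(a).
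\end{proof}

The next argument is akin to Mather's proof of acyclicity \cite{Mather}.

\begin{Lemma}\label{central}
Let $B$ be a dyadic power of $P$ in $H$. Let $\tilde H\to H$ be an epimorphism with kernel $C\le Z_m(\tilde H)$, and let $\tilde B$ be the preimage of $B$. Then $\tilde B^{(2m)}$ is a dyadic power of $P^{(2m)}$ in $\tilde H$.
\end{Lemma}

\begin{proof}
By induction, applied to $\tilde H/(C\cap Z_1(\tilde H))$, we may assume that $m=1$. It suffices to prove that $\tilde B''\cap C=1$, for then $\tilde B''\to B''$ is an isomorphism compatible with conjugation.

If two subgroups $H_1,H_2$ of $H$ commute, then commutators of lifts give a bimultiplicative map $H_1\times H_2\to C$. So the preimage of $H_1'$ commutes with the preimage of $H_2$. An element of $\tilde B''\cap C$ lies in the derived subgroup of the preimage of some $P_1'\times\dots\times P_n'$. It is therefore a product of elements $\omega_i=\prod_k[p_k,q_k]$, where $p_k,q_k$ lie in the preimage of $P_i'$. Each $\omega_i$ is in $C$, since the product of the $P_i$ is direct. Let $g,h$ be lifts of the elements from (\ref{half}). Replacing $p_k$ by $p_k^gp_k^h$ and $q_k$ by $q_k^gq_k^h$ does not change the commutators. Hence $\omega_i=\omega_i^g\omega_i^h=\omega_i^2$, and $\omega_i=1$.
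\end{proof}

\section{Tight modules}
\label{tight}

Let $L$ be a right $\F_2\Lambda$-module. A family $\mathcal G$ of finite subspaces of $L$ is {\it closed} if it is $\Lambda$-invariant, contains the subspaces of its members, and satisfies
\begin{equation}\tag{$*$}
W_i+W_j+W_k\in\mathcal G\ \text{ for all } i,j,k\le n\quad\Longrightarrow\quad W_1+\dots+W_n\in\mathcal G .
\end{equation}
We call $L$ {\it tight} if it has a finite subspace (a {\it seed}) such that every closed family containing it consists of all finite subspaces. The condition plays the role of the tameness of Bieri and Strebel \cite{BS}. The translates of a seed span $L$, because the finite subspaces of their span form a closed family. Finite modules are tight, and a tight module stays tight when $\Lambda$ is enlarged.

\begin{Lemma}\label{sum}
If $L_i$ is a tight $\Lambda_i$-module, $i=1,2$, then $L_1\oplus L_2$ and $L_1\otimes L_2$ are tight $(\Lambda_1\times\Lambda_2)$-modules.
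\end{Lemma}

\begin{proof}
Let $W_1,W_2$ be seeds, and let a closed family $\mathcal G$ contain $W_1\otimes W_2$. The subspaces $W\le L_1$ with $W\otimes W_2\in\mathcal G$ form a closed family, so all finite $W$ occur. Now fix $W$ and vary the second factor. The proof for $\oplus$ is the same.
\end{proof}

Denote by $L_1\circ L_2$ the largest nilpotent quotient of class at most $2$ of the free product of the additive groups $L_1$ and $L_2$. It is a central extension of $L_1\times L_2$ with kernel $L_1\otimes L_2$.

\begin{Lemma}\label{nilp}
Let $L_1,L_2$ be quotients of a tight $\Lambda$-module $L$. If both $L_i\rtimes\Lambda$ are finitely presented, then so is $(L_1\circ L_2)\rtimes\Lambda$.
\end{Lemma}

\begin{proof}
The group $(L_1*L_2)\rtimes\Lambda$ is the amalgam of the groups $L_i\rtimes\Lambda$ over the finitely generated group $\Lambda$, so it is finitely presented. Impose the finitely many relations saying that the two images of a seed generate a group of class at most $2$. The subspaces of $L$ with this property form a closed family, since the property is tested on triples of generators. So $L$ itself has this property.
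\end{proof}

Fix distinct irreducible polynomials $f_1=1+t,f_2,f_3,f_4\in\F_2[t]$, all different from $t$. Put $f=f_1f_2f_3f_4$ and $R=\F_2[t,f^{-1}]$. Note that $t$ is not a unit of $R$. Let $A$ be the group of invertible upper triangular $10\times10$ matrices over $R$ with last diagonal entry $1$. It acts on the module of rows $M=R^{10}$ with basis $e_1,\dots,e_{10}$. We write $e=e_{10}$. The group $A$ fixes $Re$ pointwise.

\begin{Lemma}\label{Abels}
The $A$-module $M$ is tight, and $M\rtimes A$ is finitely presented.
\end{Lemma}

\begin{proof}
The group $M\rtimes A$ is Abels' group $\mathbf A_{11}(R)$ of invertible upper triangular $11\times11$ matrices with first and last diagonal entries $1$; cf.\ \cite{Abels}. By a theorem of Strebel and Santos Rego \cite[Theorem 1.2]{SR}, the group $\mathbf A_n(R)$, $n\ge4$, is finitely presented if the upper triangular subgroup of ${\rm SL}_2(R)$ is. By Bux \cite{Bux}, this is so for the ring of $S$-integers of a global function field when $|S|\ge3$. In our case $|S|=5$.

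Next we show that $R$ is a tight $R^\times$-module. Let $R_n$ consist of the polynomials of degree less than $n$, and let a closed family contain $R_{\deg f}$. For $n>\deg f$, the space $R_n$ is the sum of the four subspaces $R_n\cap(f/f_i)\F_2[t]$, by the Chinese remainder theorem. Any three of them lie in some $f_jR_{n-\deg f_j}$. So the family contains all $R_n$ by induction, and every finite subspace of $R$ lies in some $f^{-k}R_n$.

Let $W_0$ be a seed of $R$, and let a closed family $\mathcal G$ in $M$ contain $\sum_{i\le9}W_0e_i$. The subspaces $W\le R$ with $\sum_{i\le9}We_i\in\mathcal G$ form a closed family. Hence $\mathcal G$ contains all finite subspaces of $M_0=\sum_{i\le9}Re_i$. By $A$-invariance, it contains all finite subspaces of the graph $\{v+h(v)e\mid v\in M_0\}$ of any $R$-linear map $h:M_0\to R$.

By $(*)$ it remains to show that any three vectors of the form $re_i$ span a member of $\mathcal G$. For each of them with $i=10$ choose three indices $j,j',j''\le9$ not used elsewhere, and replace the vector $re$ by the four vectors
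$$
e_j,\qquad e_{j'},\qquad e_{j''},\qquad e_j+e_{j'}+e_{j''}+re .
$$
This only enlarges the span. Any three of these four vectors project to a basis of $Re_j+Re_{j'}+Re_{j''}$. Hence any three vectors of the whole new list lie on one graph, and $(*)$ applies again.
\end{proof}

Write $b(m)$ for $m\in M$ regarded as an element of $M\rtimes A$. This group acts on $V=\F_2o\oplus M$: the subgroup $A$ fixes $o$, while $b(m)$ fixes $M$ pointwise and sends $o$ to $o+m$. For $d\ge2$ put
$$
L_d=\F_2\one\oplus\big(M\otimes V^{\otimes(d-1)}\big),\qquad \Lambda_d=A\times(M\rtimes A)^{d-1},
$$
where $\one$ is a fixed vector and the tensor products are over $\F_2$. The subspace $(Re)^{\otimes d}$ is fixed pointwise by $\Lambda_d$.

\begin{Lemma}\label{Ld}
The $\Lambda_d$-module $L_d$ is tight, and $L_d\rtimes\Lambda_d$ is finitely presented.
\end{Lemma}

\begin{proof}
Suppose that a $\Lambda$-module $L$ has both properties. Then $L\otimes V$ is tight over $\Lambda\times A$ by Lemma \ref{sum}. The group
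$$
(L\otimes V)\rtimes(\Lambda\times(M\rtimes A))\cong(L\circ M)\rtimes(\Lambda\times A)
$$
is finitely presented by Lemma \ref{nilp}, applied to the tight module $L\oplus M$. (The retracts $\Lambda$ and $A$ are finitely presented.) Now use induction, starting from Lemma \ref{Abels}. The summand $\F_2\one$ affects neither property.
\end{proof}

Given non-zero $p_1,\dots,p_d\in R$, multiply the copy of $M$ in the $i$-th factor of $L_d$ and of $\Lambda_d$ by $p_i$, and fix $\one$, $o$ and the copies of $A$. We obtain an injective endomorphism of $L_d\rtimes\Lambda_d$, the {\it scaling} by $(p_1,\dots,p_d)$. The group $\Lambda_d$ is the semidirect product of a unitriangular group of derived length $4$ and a diagonal group. Scalings commute with each other, map the former into itself and fix the latter. So {\it an extension of $\Lambda_d$ by an abelian group of invertible scalings, or its ascending HNN-extension by one scaling, has derived length at most $5$.}

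\section{Presentations of Boolean powers}
\label{Boolean}

Let $J=\F_3^2$. The involutions $\xi={\rm diag}(1,-1)$ and $\eta=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ generate a dihedral group $D$ of order $8$ acting on $J$, with $z=[\xi,\eta]=-1$. For a group $H$ and $g\in H$, let $g_j\in H^J$ have the coordinate $g$ at $j$ and $1$ elsewhere. The group $D$ acts on $H\wr J$ through its action on $J$, and it fixes all $g_0$. Put
$$
H^\circ=\Big\{(h(j))\in H^J\ \Big|\ \prod_jh(j)\in H'\Big\},\qquad \widehat H=H^\circ\rtimes J .
$$
The group $H^\circ$ is generated by the elements $g_i^{-1}g_j$, since $[g_i^{-1}g_j,h_i^{-1}h_k]=[g^{-1},h^{-1}]_i$ for distinct $i,j,k$. Hence $\widehat H$ is generated by the conjugates $j^{g_0}$ of the non-trivial elements $j\in J$. They have order $3$ and are inverted by $z$.

Let $F$ be a free group of finite rank. Then $F^\circ$ projects onto all pairs of factors, so $F^\circ$ and $\widehat F$ are finitely presented. Fix a finite $D$-invariant generating set $\mathcal A$ of $\widehat F$ consisting of elements $j^{g_0}$. For a normal subgroup $K$ of $F$, the kernel of the epimorphism $F^\circ\to(F/K)^\circ$ is $K^*=K^J\cap F^\circ$. Clearly
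\begin{equation}\label{comm}
[K^*,F^\circ]\le[K,F]^J,\qquad\quad [v,\,g_0g_j^{-1}]=[w,g]_0 ,
\end{equation}
where $v\in F^\circ$ is any element with the coordinates $w$ at $0$ and $1$ at $j\ne0$.

\begin{Lemma}\label{inherit}
Let $B$ be a dyadic power of $P$ in $H$, and let $H/B$ have derived length at most $k$. If $Y$ is non-empty, compact and totally disconnected, then $C(Y,(B')^J)$ is a dyadic power of $P'$ in $C(Y,H^\circ)$, and the quotient has derived length at most $k+1$.
\end{Lemma}

\begin{proof}
Finitely many functions are constant on the parts of one clopen partition of $Y$. Conjugation by $g\in H$ in the $i$-th coordinate is induced by $g_ig_j^{-1}\in H^\circ$, $j\ne i$. The quotient embeds in a Cartesian power of $H/B'$.
\end{proof}

Now let $L$ be a tight $\Lambda$-module with a fixed vector $\one\ne0$, and let $L\rtimes\Lambda$ be finitely presented. Let $X$ be the compact space of linear maps $x:L\to\F_2$ with $x(\one)=1$. We regard $\ell\in L$ as a function on $X$. The group $\Lambda$ acts on $X$ by $\ell(\gamma x)=\ell^\gamma(x)$, and on functions by $g^\gamma(x)=g(\gamma x)$. By Lemma \ref{nilp} the group
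$$
\Theta=(L\circ L)\rtimes\Lambda
$$
is finitely presented. Write $\xi(\ell)$ and $\eta(\ell)$ for the two copies of $\ell$, and put
$$
\zeta(\ell,m)=[\xi(\ell),\eta(m)],\qquad \zeta(m)=\zeta(\one,m).
$$
The map $\zeta$ is biadditive, with values in the center of $L\circ L$. Sending $\xi(\ell)$ and $\eta(\ell)$ to the functions $\xi^{\ell(x)}$ and $\eta^{\ell(x)}$ defines a homomorphism $\Theta\to C(X,D)\rtimes\Lambda$, which takes $\zeta(\ell,m)$ to $z^{\ell(x)m(x)}$. In this way $\Theta$ acts on $C(X,\widehat F)$.

\begin{Proposition}\label{cover}
There are a finitely presented group $\Delta=N\rtimes\Theta$ and a $\Theta$-equivariant epimorphism $N\to C(X,\widehat F)$ whose kernel is central in $N$. The group $N$ is generated by the $\Theta$-conjugates of a copy of $\mathcal A$, which maps to the constant functions $a\in\mathcal A$.
\end{Proposition}

\begin{proof}
Take a seed $W_0\ni\one$, and write $a_\ell=[a,\zeta(\ell)]$. Let $\Delta$ be the quotient of $\widehat F*\Theta$ by the following relations, where $a,b\in\mathcal A$, $\ell,m\in W_0$, and $\gamma$ runs over a finite generating set of $\Lambda$:
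\begin{gather}
a^\gamma=a,\qquad a^{\zeta(\one)}=a^{-1};\label{r1}\\
[a,a^{\zeta(\ell)}]=1,\qquad a^{\zeta(\ell,m)}=\big(a\,a^{\zeta(\ell)}a^{\zeta(m)}\big)^{-1}a^{\zeta(\ell+m)};\label{r2}\\
[a_\ell,b_{\ell+\one}]=1;\label{r3}\\
a^{\xi(\ell)}=a_{\ell+\one}\,(a^\xi)_\ell,\qquad a^{\eta(\ell)}=a_{\ell+\one}\,(a^\eta)_\ell .\label{r4}
\end{gather}
They hold in $C(X,\widehat F)\rtimes\Theta$. Indeed, there $a_\ell$ equals $a$ on $\{\ell=1\}$ and $1$ elsewhere, and the functions $\chi_\ell=(-1)^\ell\in C(X,\F_3)$ satisfy $(-1)^{\ell m}=-1-\chi_\ell-\chi_m+\chi_{\ell+m}$.

{\it Step 1: the relations {\rm(\ref{r2})} hold in $\Delta$ for all $\ell,m\in L$.}
Fix $a$. For a subspace $W\ni\one$ let $C_W$ be the ring spanned by the $\chi_\ell$, $\ell\in W$. Characters are linearly independent, so all linear relations among the $\chi_\ell$ follow from $\chi_{\ell+\one}=-\chi_\ell$. Suppose that the first relation (\ref{r2}) holds on $W$. Then $\chi_\ell\mapsto a^{\zeta(\ell)}$ extends to a homomorphism $\varphi\mapsto a[\varphi]$ from the additive group of $C_W$ to $\Delta$. Conjugating by $\zeta(W)$, we see that the second relation for a pair $\ell,m\in W$ is equivalent to
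\begin{equation}\label{phase}
a[\varphi]^{\zeta(\ell,m)}=a[(-1)^{\ell m}\varphi]\quad\text{for all }\varphi\in C_W .
\end{equation}
This condition is preserved by addition in $\ell$ and in $m$.

Call a finite subspace $W$ good if (\ref{r2}) holds on $W+\F_2\one$. The good subspaces form a $\Lambda$-invariant family that contains $W_0$ and the subspaces of its members. So we only have to check $(*)$. Let $W=W_1+\dots+W_n$, where $\one\in W_i$ and all $W_i+W_j$ are good. By the preceding paragraph it suffices to prove the first relation (\ref{r2}) on $W$. We assume it for some $m\in W$ and deduce it for $m+\ell$, where $\ell\in W_j$.

Put $p=a_\ell=a[1_{\{\ell=1\}}]$ and $q=a_{\ell+\one}=a[1_{\{\ell=0\}}]$. These elements commute, $a=pq$, and $p^3=1$. The element $\alpha=\zeta(\ell,m)$ centralizes $q$, and $\alpha'=\zeta(\ell+\one,m)$ centralizes $p$. Indeed, this holds by (\ref{phase}) when $m$ is replaced by an element of any $W_i$, and $m$ is a sum of such elements. Since $\alpha\alpha'=\zeta(m)$, we can put
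$$
\bar p=p^{\zeta(m)}=p^\alpha,\qquad \bar q=q^{\zeta(m)}=q^{\alpha'} .
$$
Conjugating $[p,q]=1$ by $\alpha$, $\alpha'$ and $\alpha\alpha'$ shows that $\langle p,\bar p\rangle$ commutes with $\langle q,\bar q\rangle$. Hence $1=[a,a^{\zeta(m)}]=[p,\bar p][q,\bar q]$. So $k=[p,\bar p]$ lies in $\langle q,\bar q\rangle$, and therefore commutes with $p$ and with $\alpha$. The first fact gives $k^3=[p^3,\bar p]=1$. The second gives $k=[\bar p,p]=k^{-1}$, because $\alpha^2=1$. Thus $k=1$, and $p,\bar p,q,\bar q$ commute pairwise. In particular $a=pq$ commutes with $a^{\zeta(\ell+m)}=\bar p^{-1}\bar q$, as required.

{\it Step 2: disjoint pieces commute.}
Now $a[\varphi]$ is defined for all $\varphi\in C_L=C(X,\F_3)$, and (\ref{phase}) holds for $W=L$. For a clopen set $U$ put $a_U=a[1_U]$. Let $N_U$ be generated by all $a_{U'}$ with $a\in\mathcal A$ and $U'\subset U$, and put $N=N_X$.

The relations (\ref{r3}) and (\ref{r4}) hold for all $\ell$ in the spanning set $\Omega=\bigcup_\gamma W_0^\gamma$. Conjugating (\ref{r3}) by $\zeta(\ell,m)\zeta(\ell+\one,m')$ shows that $a[\chi_m1_{\{\ell=1\}}]$ commutes with $b[\chi_{m'}1_{\{\ell=0\}}]$ for all $m,m'\in L$. Thus $N_{\{\ell=1\}}$ commutes with $N_{\{\ell=0\}}$ for $\ell\in\Omega$. Two disjoint clopen sets $U,U'$ are unions of parts of the partition defined by finitely many $\ell\in\Omega$, and distinct parts are separated by one of these $\ell$. Therefore $[N_U,N_{U'}]=1$.

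{\it Step 3: the kernel.}
The group $N$ is generated by the elements $a^{\zeta(m)}$. It is normalized by $\Lambda$, and by (\ref{r4}) also by $\xi(\ell)$ and $\eta(\ell)$ for $\ell\in\Omega$. So $N$ is normal and $\Delta=N\rtimes\Theta$. The image of $a_U$ is the function equal to $a$ on $U$ and to $1$ elsewhere, so $N$ maps onto $C(X,\widehat F)$.

For a word $w$ in $\mathcal A$, let $w_U$ be the result of substituting $a_U$ for each $a$. By Step 2, every element of $N$ has the form $\prod_i(w_i)_{U_i}$ for a partition of $X$ into non-empty clopen sets $U_i$. If it lies in the kernel, then each $w_i$ is trivial in $\widehat F$, and hence in $\Delta$. Thus $(w_i)_{U_i}(w_i)_{X\setminus U_i}=1$. So $(w_i)_{U_i}$ lies in $N_{U_i}\cap N_{X\setminus U_i}$, which is central in $N$.
\end{proof}

\section{The encoding of relations}
\label{encoding}

We say that a group has a {\it lamplighter presentation} if it is obtained from a finitely presented group by imposing on two elements $u,s$ the relations $[u,u^{s^n}]=1$, $n\ge1$.

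A subshift over a finite alphabet is {\it effective} if it is defined by a recursively enumerable set of forbidden patterns, and is {\it of finite type} if this set can be chosen finite. We use the following theorem of M.~Hochman \cite{Hochman}, which was sharpened in \cite{AS,DRS}. {\it For every non-empty effective $\Z^2$-subshift $S$ there are $d\ge2$, a $\Z^d$-subshift of finite type $S_1$, and a continuous surjection $S_1\to S$ commuting with the action of $\Z^2\le\Z^d$.}

\begin{Proposition}\label{first}
Let a finitely generated recursively presented group $G$ contain a dyadic power $B$ of $P$, and let $G/B$ have derived length at most $k$. Then some group $E_1$ with a lamplighter presentation contains a dyadic power of $P^{(5)}$ with quotient of derived length at most $k+13$.
\end{Proposition}

\begin{proof}
Let $G=F/K$ with $F$ free of finite rank. Take a computable list $r_0,r_1,\dots$ of all words representing elements of $K$. Inserting empty words in the list, we may assume that $|r_n|\le n$. Pad $r_n$ with blanks to a word $\bar r_n$ of length $n$. Our alphabet consists of the generators of $F$, their inverses, the blank and a marker $\#$. Define a $\Z^2$-subshift $S$ by two conditions:

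(i) in each row, the word between two consecutive markers is one of the $\bar r_n$;

(ii) for every $n$, each square of side $2^{n+2}$ contains the horizontal word $\#\bar r_n\#$.

\noindent
This subshift is effective. It is not empty: let the row number $2^n(2i+1)$ be periodic with period $\#\bar r_n$, and let the row number $0$ be blank. Take $S_1$ from Hochman's theorem, with alphabet contained in some $\F_2^{\,r}$.

Let the $i$-th generator $\tau_i$ of $\Z^d$ act on $L_d\rtimes\Lambda_d$ as the scaling by $f_1^r$ in the $i$-th factor. Apply Section \ref{Boolean} to $L=L_d$ and $\Lambda=\Lambda_d\rtimes\Z^d$. Then $\Theta$ has derived length at most $7$. Consider the vectors $\ell_j=f_1^je\otimes e\otimes\dots\otimes e$ for $0\le j<r$. Their $\Z^d$-translates are fixed by $\Lambda_d$ and, together with $\one$, are linearly independent. Evaluating these translates gives a continuous $\Z^d$-equivariant surjection $X\to(\F_2^{\,r})^{\Z^d}$ that is constant on $\Lambda_d$-orbits. Let $Y$ be the preimage of $S_1$, and let $\pi:Y\to S$ be the resulting map. The set $Y$ is non-empty, closed and $\Lambda$-invariant. Its complement is the union of the translates of a single clopen set $U_0$.

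Let $\Delta_1$ be the quotient of $\Delta$ by the finitely many relations $a_{U_0}=1$, $a\in\mathcal A$. By (\ref{phase}) they imply that $N_{U_0}$ is trivial, and by compactness so is $N_U$ for every clopen $U$ disjoint from $Y$. Hence $\Delta_1$ maps onto $C(Y,\widehat F)\rtimes\Theta$, with kernel central in the image of $N$.

Fix a non-trivial $c\in J$. Write the elements of $F^J$ as $3\times3$ arrays whose rows correspond to the cosets of $\langle c\rangle$, with the coordinate $0$ in the upper left corner. Define a homomorphism $\iota:F\to F^\circ$ on the free generators $g$ by
$$
\iota(g)=\begin{pmatrix}g&1&1\\ g&g&1\\ g^{-1}&g^{-1}&g^{-1}\end{pmatrix}.
$$
For $w\in F$, the first two rows of $\iota(w)$ are $(w,1,1)$ and $(w,w,1)$, and the third row is constant. It follows that $v(w)=[c,c^{\iota(w)}]$ has first row $(w,w^{-2},w)$, that its second row consists of powers of $w$, and that its third row is trivial.

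Define $u,y\in C(Y,\widehat F)$ in terms of the symbol of $\pi(x)$ at the origin. Put $u(x)=c$ if this symbol is $\#$, and $u(x)=1$ otherwise. Let $y(x)$ be the image of the symbol under $\iota$, where blanks and markers count as $1$. Put $s=\tau_1y^{-1}$. For $n\ge1$ we have
$$
u^{s^n}(x)=u(\tau_1^nx)^{\iota(w^{-1})},
$$
where $w$ is the word in the positions $(0,0),\dots,(n-1,0)$ of $\pi(x)$. So the value of $[u,u^{s^n}]$ at $x$ is $v(w^{-1})$ if $\pi(x)$ has markers at $(0,0)$ and $(n,0)$, and is $1$ otherwise.

Let $T$ be the normal closure of these commutators in $C(Y,\widehat F)\rtimes\Theta$. We claim that
$$
C(Y,[K,F]^J)\le T\le C(Y,K^*).
$$
The second inclusion follows from (i). For the first, take $w\in K$, $g\in F$ and $x\in Y$. By (ii), some $\Z^2$-translate of some $[u,u^{s^n}]$ equals $v(w)$ on a neighborhood of $x$. Let $U$ be a clopen subset of this neighborhood, and take the commutator with the function equal to $g_0g_j^{-1}$ on $U$ and to $1$ elsewhere, where $j$ is in the third row. By (\ref{comm}), $T$ contains the function equal to $[w,g]_0$ on $U$ and to $1$ elsewhere. Compactness and conjugation by $J$ give the claim.

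Lift $u$ and $s$ to $\Delta_1$, and let $E_1$ be obtained by imposing the relations $[u,u^{s^n}]=1$. Then $E_1$ maps onto $C(Y,\widehat G)\rtimes\Theta$. By (\ref{comm}), the group $C(Y,K^*)/T$ is central in $C(Y,F^\circ)/T$. So the kernel of this map lies in $Z_2(\tilde H)$, where $\tilde H\le E_1$ is the preimage of $C(Y,G^\circ)$.

Let $\tilde B$ be the preimage of $C(Y,(B')^J)$. It is normal in $E_1$, and the quotient has derived length at most $(k+1)+1+7$. By Lemmas \ref{inherit} and \ref{central}, the subgroup $\tilde B^{(4)}$ is the required dyadic power.
\end{proof}

\section{Embeddings of arbitrary recursively presented groups}
\label{arbitrary}

The next lemma gives an endomorphic presentation in the sense of L.~Bartholdi \cite{Bar}. It is based on the endomorphism of $\Z\wr\Z$ used by Baumslag and Remeslennikov.

\begin{Lemma}\label{endo}
Let $E_1$ have a lamplighter presentation, and let $E=E_1\times(\Z\wr\Z)$. Then $E=F/K$, where $F$ is a free group of finite rank with endomorphisms $\phi_0,\phi_1$ and a finite subset $\mathcal R$ such that

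(a) $K$ is the least normal subgroup containing $\mathcal R$ with $\phi_0(K),\phi_1(K)\le K$;

(b) $\phi_0$ is injective both on $F$ and on $E$;

(c) on $E_1$, the map $\phi_0$ is the identity and $\phi_1$ is trivial.
\end{Lemma}

\begin{proof}
Let $F_2$ be free on $u,s$. We can write $E_1$ as the quotient of a free group $F_1$ of finite rank by a finite set $\mathcal R_1$ and the words $h([u,u^{s^n}])$, for a homomorphism $h:F_2\to F_1$. Put $F=F_1*F_2$. Let $\phi_0$ fix $F_1$ and $s$, and send $u$ to $uu^s$. Let $\phi_1$ be trivial on $F_1$ and equal to $h$ on $F_2$. Both maps induce endomorphisms of $E$, and (c) is clear. Property (b) holds because $uu^s$ and $s$ do not commute in $F_2$, and because multiplication by $1+s$ is injective on $\Z[s^{\pm1}]$.

Let $\mathcal R$ consist of $\mathcal R_1$, of $[u,u^s]$, and of the commutators of the generators of $F_1$ with $u$ and $s$. Work modulo the subgroup described in (a), and write $u_i=u^{s^i}$. Let $n\ge2$, and suppose that $u_i$ and $u_j$ commute whenever $|i-j|<n$. Then
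$$
1=\phi_0([u_0,u_{n-1}])=[u_0u_1,u_{n-1}u_n]=[u_0,u_n].
$$
So all relations of $\Z\wr\Z$ hold. Their images under $\phi_1$ are the remaining relations of $E_1$.
\end{proof}

A group defined by the iterates of one injective endomorphism embeds in a finitely presented ascending HNN-extension, as in R.I.~Grigorchuk's example \cite{Grig}. With two endomorphisms, two stable letters would generate a free group. We therefore let a single stable letter act as $\phi_0$ on one half of a Boolean power and as $\phi_1$ on the other half.

From now on $L=L_2=\F_2\one\oplus(M\otimes V)$ and $\Lambda=\Lambda_2$, and $\sigma$ is the scaling by $(t,t)$. It induces an endomorphism of $\Theta$, and it acts on $X$ by $\ell(\sigma x)=\ell^\sigma(x)$. Thus $\gamma\sigma x=\sigma\gamma^\sigma x$ for $\gamma\in\Lambda$. Put $\lambda=e\otimes o$ and
$$
I_0=(e\otimes tM)+\F_2(e\otimes e+\one),\qquad I=\sum_{n\ge0}I_0^{\sigma^n},\qquad Y=\{x\in X\mid x(I)=0\}.
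$$
Here $I_0$ is a finitely generated $\Lambda$-submodule of $L$. The set $Y$ is closed, and $\Lambda$ and $\sigma$ map it into itself.

\begin{Lemma}\label{Y}
The set $Y$ is not empty, and for every $x\in Y$:

(a) $\lambda(\gamma^\sigma x)=\lambda(x)$ for all $\gamma\in\Lambda$;

(b) $\lambda(b(e)x)=\lambda(x)+1$;

(c) there is $x'\in Y$ with $\sigma x'=x$ and $\lambda(x')=0$.
\end{Lemma}

\begin{proof}
The subspaces $t^ne\otimes M$, $n\ge0$, are independent, and $t^ne\notin t^{n+1}M$. So $\one\notin I$, and $Y$ is not empty. Both copies of $A$ fix $\lambda$, and $\lambda^{b(m)}=\lambda+e\otimes m$. This gives (a) and (b).

Since $e\notin tM$, the subspaces $L^\sigma$ and $e\otimes V$ meet trivially. So we can choose $x'$ such that $x'(\ell^\sigma)=x(\ell)$ for all $\ell\in L$, while $x'$ vanishes on $\lambda$ and on $e\otimes tM$, and $x'(e\otimes e)=1$. Then $x'$ vanishes on $I=I_0+I^\sigma$, which proves (c).
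\end{proof}

\begin{Proposition}\label{second}
Let a group $E_1$ with a lamplighter presentation contain a dyadic power $B$ of $P$, and let $E_1/B$ have derived length at most $k$, where $k\ge2$. Then $P^{(7)}$ embeds in the derived subgroup of a finitely presented group $\Pi\preceq_{k+15}P^{(7)}$.
\end{Proposition}

\begin{proof}
Take $E=F/K$, $\phi_0$, $\phi_1$ and $\mathcal R$ from Lemma \ref{endo}. Extend each $\phi_i$ to $\widehat F\rtimes D$, coordinatewise on $F^\circ$ and identically on $J$ and $D$.

{\it Step 1: an ascending HNN-extension.}
For $g\in C(Y,\widehat F\rtimes D)$ put
\begin{equation}\label{sigma}
g^\sigma(x)=\phi_{\lambda(x)}\big(g(\sigma x)\big).
\end{equation}
By Lemma \ref{Y}(a) we have $(g^\gamma)^\sigma=(g^\sigma)^{\gamma^\sigma}$. So $\sigma$ is an endomorphism of $C(Y,\widehat F\rtimes D)\rtimes\Lambda$, and it is injective by Lemmas \ref{Y}(c) and \ref{endo}(b). Let $\Gamma$ be the corresponding ascending HNN-extension, with the stable letter also called $\sigma$. For a subgroup $C$ with $C^\sigma\le C$, write $C^\infty$ for the ascending union of the subgroups $\sigma^nC\sigma^{-n}$. Put
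$$
\mathcal F=C(Y,F^\circ)^\infty,\qquad \mathcal K=C(Y,K^*)^\infty .
$$
Formula (\ref{sigma}) defines an injective endomorphism of $C(Y,E^\circ)$ too, and $\mathcal F/\mathcal K$ is the corresponding ascending union of copies of $C(Y,E^\circ)$. By Lemma \ref{endo}(c), this endomorphism maps $C(Y,(B')^J)$ into itself. So Lemma \ref{inherit} shows that $\mathcal F/\mathcal K$ contains a dyadic power $\mathcal B$ of $P'$ with quotient of derived length at most $k+1$.

{\it Step 2: finitely many relators almost generate $\mathcal K$.}
Fix a non-trivial $c\in J$. Let $\Gamma_1\le\Gamma$ be generated by $C(Y,\widehat F)$, the image of $\Theta$, and $\sigma$. Let $T$ be the normal closure in $\Gamma_1$ of the constant functions $\rho_0\rho_c^{-1}$, $\rho\in\mathcal R$. Then $T\le\mathcal K$. We claim that
\begin{equation}\label{Z2}
\mathcal K/T\le Z_2(\mathcal F/T).
\end{equation}
Let $T_1/T$ be the center of $\mathcal F/T$. The subgroup $T_1$ is normal in $\Gamma_1$. For a clopen set $U\subset Y$ and $g\in C(Y,F^\circ)$, let $g|_U$ be equal to $g$ on $U$ and to $1$ elsewhere.

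We first note that $g\in T_1$ implies $g|_U\in T_1$. By (\ref{sigma}), the map $\sigma^n$ takes functions supported in $U$ to functions supported in the preimage of $U$ under $\sigma^n$, and similarly for $Y\setminus U$. Hence $\mathcal F$ is a direct product of two subgroups, the first containing $g|_U$ and the second containing $g|_{Y\setminus U}$. If $h_1$ is the first component of $h\in\mathcal F$, then $[g|_U,h]=[g,h_1]\in T$.

Now let $K_1$ be the set of $v\in F^\circ$ such that the constant function $v$ lies in $T_1$. It is a normal subgroup of $\widehat F$. If $v\in K_1$ and $i\in\{0,1\}$, then $T_1$ contains
$$
v^\sigma|_{\{\lambda=i\}}=\phi_i(v)|_{\{\lambda=i\}} .
$$
By Lemma \ref{Y}(b), the conjugate of this function by $b(e)$ is $\phi_i(v)|_{\{\lambda\ne i\}}$. So $\phi_i(v)\in K_1$. Thus $K_1$ contains $w_0w_c^{-1}$ for all images $w$ of elements of $\mathcal R$ under compositions of $\phi_0$ and $\phi_1$. These images generate $K$ as a normal subgroup, so $[K,F]^J\le K_1$ by (\ref{comm}). Restricting to clopen sets and conjugating by powers of $\sigma$, we get $C(Y,[K,F]^J)^\infty\le T_1$. Hence $[\mathcal K,\mathcal F]\le T_1$, which is (\ref{Z2}).

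{\it Step 3: the presentation.}
Take $\Delta=N\rtimes\Theta$ from Proposition \ref{cover}. Define a finitely presented group $\Pi_1$ by adding a generator $\sigma$ and the following relations:

(i) $\sigma$ conjugates each generator $\theta$ of $\Theta$ to its image $\theta^\sigma\in\Theta$;

(ii) $\sigma$ conjugates each $a\in\mathcal A$ to a fixed preimage in $N$ of $x\mapsto\phi_{\lambda(x)}(a)$;

(iii) $\zeta(\ell)=1$ for $\ell$ in a finite generating set of the module $I_0$.

\noindent
These relations hold in $\Gamma_1$, so $\Pi_1$ maps onto $\Gamma_1$. Let $N_1$ be the image of $N$ in $\Pi_1$. By (i) and (ii) we have $N_1^\sigma\le N_1$, and $N_1^\infty$ is normal in $\Pi_1$. The quotient $\Pi_1/N_1^\infty$ has derived length at most $2+5$. Indeed, the ascending union of the conjugates of the image of $L\circ L$ is a normal subgroup of class at most $2$, and what remains is an image of the ascending HNN-extension of $\Lambda$.

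By (i) and (iii), $\zeta(\ell)=1$ in $\Pi_1$ for all $\ell\in I$. A clopen subset of $X\setminus Y$ is a finite disjoint union of clopen sets $U$, on each of which some $\ell\in I$ is identically $1$. For such $U$ we have $a_U=[a_U,\zeta(\ell)]=1$ in $\Pi_1$ by (\ref{phase}). Hence the kernel of $N_1\to C(Y,\widehat F)$ is the image of the central kernel from Proposition \ref{cover}. It follows that $N_1^\infty$ is a central extension of $C(Y,\widehat F)^\infty$.

Finally, let $\Pi$ be the quotient of $\Pi_1$ by preimages in $N_1$ of the finitely many functions $\rho_0\rho_c^{-1}$, one for each $\rho\in\mathcal R$. Let $\tilde H$ be the image in $\Pi$ of the preimage of $\mathcal F$ in $N_1^\infty$. Since $\widehat F/F^\circ$ is abelian, $\Pi^{(8)}\le\tilde H$. The group $\tilde H$ is a central extension of $\mathcal F/T$. By (\ref{Z2}), it maps onto $\mathcal F/\mathcal K$ with kernel in $Z_3(\tilde H)$.

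Let $\tilde B\le\tilde H$ be the preimage of $\mathcal B$. Then $\Pi^{(k+9)}\le\tilde B$. By Lemma \ref{central}, the subgroup $\tilde B^{(6)}$ is a dyadic power of $P^{(7)}$ in $\tilde H$. It lies in $\Pi'$ and contains $\Pi^{(k+15)}$, which proves the proposition.
\end{proof}

{\bf Proof of Theorem \ref{main}.}
By Lemma \ref{wreath}(b), $G$ embeds in a finitely generated recursively presented group $H\preceq_2G$. Twelve applications of Lemma \ref{wreath}(a) give a finitely generated recursively presented group $P$ with $H\le P^{(12)}$ and $P^{(12)}\preceq_0H$. By Lemma \ref{dyadic} and Proposition \ref{first}, some group with a lamplighter presentation contains a dyadic power of $P^{(5)}$ with quotient of derived length at most $15$. Proposition \ref{second} gives a finitely presented group $\Pi_0\preceq_{30}P^{(12)}$ with $P^{(12)}\le\Pi_0'$. Thus $G\le\Pi_0'$ and $\Pi_0\preceq_{32}G$. Lemma \ref{wreath}(c) completes the proof. $\Box$

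\medskip

{\bf Proof of Theorem \ref{var} and of the corollaries.}
If $G$ belongs to a variety $\V$, or to a class $\mathcal X$ as in Corollary \ref{classes}, then so do all finitely generated subgroups of $\Pi^{(33)}$, and hence so does $\Pi^{(33)}$. This gives both corollaries and the first statement of Theorem \ref{var}. For the second statement, enumerate all recursively enumerable sets of words in countably many generators. Each of them, together with all values of the laws of $\V$, defines a group. The restricted direct product of these groups is recursively presented, belongs to $\V$, and contains every recursively presented group from $\V$. Apply the first statement to it. $\Box$

\section{Further discussion}
\label{further}

We have not tried to minimize the number $33$. However, the solvable quotient in Theorem \ref{main} cannot be made abelian.

\begin{Example}
Suppose that $\Q$ embeds in a finitely generated group $\Pi\preceq_1\Q$. Then $\Pi$ is metabelian, which is impossible because $\Q$ is not a Hall group \cite[Theorem 1]{MO}. More generally, by \cite[Example 2]{MO}, a full unitriangular group over $\Q$ of derived length $l$ does not embed in a finitely generated solvable group of length $l+1$. These groups are recursively presented. So for no variety $\V=\A^l$ can the exponent in Theorem \ref{var} be less than $2$.
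\end{Example}

\begin{Problem}
What is the least number that can replace $33$ in Theorem \ref{main}? Is it $2$, as in the Neumanns' theorem?
\end{Problem}

Our group $\Pi$ has elements of orders $2$ and $3$. We have also not determined the central kernels, which survive in the solvable quotient of $\Pi$. This leaves the following open.

\begin{Problem}
In Theorem \ref{main}, can $\Pi$ be chosen torsion free when $G$ is? Can it be chosen with decidable word problem when $G$ has decidable word problem?
\end{Problem}

\end{document}
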